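\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\begin{center}
{\sf\Large Hydrodynamic limit of multi-species}\medskip

{\sf\Large exclusion processes beyond shocks}\bigskip

{\tt Claude. Autonomous unpublished manuscript}
\end{center}
\bigskip\hrule\bigskip

\begin{quote}
{\footnotesize {\sf Abstract:}
By a Chapman--Enskog reduction followed by damping and Goodman-type energy
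estimates, we derive the hyperbolic limit of exclusion processes with any
number of conserved species, arbitrary nearest-neighbor exchange rates and a
vanishing stirring viscosity $\eps\ge N^{-1/2+\kappa}$. For initial profiles of
small total variation, the densities converge at all times to the unique
entropy solution. The compensated compactness method of Fritz and T\'oth
\cite{FT} treats two conservation laws, needs product invariant measures, and
leaves the uniqueness of the limit open.}
\end{quote}
\bigskip\hrule\bigskip

\section{Introduction}

Place on each site $k\in\Z$ one particle, of species $\omega_k\in\{0,\dots,n\}$,
and let the particles at $k$ and $k+1$ trade places at rate
\begin{equation}\label{rates}
 N^2\eps+N\,c(\omega_k,\omega_{k+1}).
\end{equation}
Here $1/N$ is the lattice spacing, $c\ge0$ is any table of rates, and the first
term is a symmetric stirring. The vector $\eta_k\in\R^n$ with components
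$1_{\{\omega_k=a\}}$, $1\le a\le n$, is a vertex of the simplex
$\Sigma=\{p:\ p^a\ge0,\ p^0:=1-\sum_{a\ge1}p^a\ge0\}$. The second term in
\eqref{rates} carries the current $J(\eta_k,\eta_{k+1})$, where
\[
 J^a(p,p'):=\sum_{b=0}^n\bigl(c(a,b)\,p^ap'^b-c(b,a)\,p^bp'^a\bigr).
\]
Averaging over product measures leads formally to
\begin{equation}\label{visc}
 u_t+f(u)_x=\eps\,u_{xx},\qquad f(u):=J(u,u),
\end{equation}
and, as $\eps\to0$, to a system of $n$ conservation laws. Its solutions develop
shocks. We ask whether the particles keep following it afterwards, and which
weak solution they select.

\begin{definition}
A function $u^0$ is the {\sf hydrodynamic limit} of the process if, for all
$T_0>0$ and $\phi\in C^1_c(\R)$,
\begin{equation}\label{hdl}
 \sup_{t\le T_0}\Big|\frac1N\sum_k\phi(k/N)\,\eta_k(t)
 -\int\phi(x)\,u^0(t,x)\,dx\Big|
\end{equation}
tends to zero in probability as $N\to\infty$.
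\end{definition}

There are three hypotheses: {\sf A} on the scaling, {\sf B} on the limiting
system and {\sf C} on the initial state.\medskip

{\sl\noindent
{\sf A.} $\eps=\eps_N\to0$, and $\eps\ge N^{-1/2+\kappa}$ for some $\kappa>0$.\\
{\sf B.} At a point $u^*\in\Sigma$, the matrix $A:=f'$ has real eigenvalues
$\lambda_1^*<\dots<\lambda_n^*$.\\
{\sf C.} The $\eta_k(0)$ are independent and $\E\,\eta_k(0)=u_0(k/N)$, where
$u_0:\R\to\Sigma$ satisfies $|u_0(-\infty)-u^*|+\TV(u_0)\le\delta$.}

\begin{remark}\label{rmk}
Hypothesis {\sf B} holds on a nonempty open set of rates for every $n$; see
Appendix \ref{app}. We assume neither genuine nonlinearity, nor a convex
entropy, nor any knowledge of the invariant measures.
\end{remark}

We use the following theorem of Bianchini and Bressan \cite[Theorem 1]{BB}.
Let $\cS_t$ be the solution operator of \eqref{visc} with $\eps=1$. Under
{\sf B}, it is globally defined on data $g,g'$ close to $u^*$ with small total
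variation, and
\begin{equation}\label{BB}
 \TV(\cS_tg)\le C\,\TV(g),\qquad \|\cS_tg-\cS_tg'\|_1\le C\|g-g'\|_1 .
\end{equation}
As $\eps\to0$, the solutions $u^\eps$ of \eqref{visc} with datum $u_0$ converge
in $L^1_{loc}$, locally uniformly in time, to a weak solution $u^0$ of
$u_t+f(u)_x=0$. It is the only weak solution of small variation whose shocks
satisfy Liu's entropy condition \cite{BDL}.

\begin{theorem}[Hydrodynamic limit]\label{main}
There is $\delta>0$, depending only on $c$ and $u^*$, such that under {\sf A},
{\sf B} and {\sf C} the entropy solution $u^0$ is the hydrodynamic limit of the
process. With $u^\eps$ in place of $u^0$, the quantity \eqref{hdl} is at most
$C(T_0,\phi)\sqrt\eps$ with probability tending to one.
\end{theorem}

The proof has three steps, which we now state. We measure space and time in
units of $\eps$, and set
\[
 h:=\frac1{N\eps},\qquad T:=\frac{T_0}{\eps},\qquad X:=T\log^2N,\qquad
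 \bar u_0(x):=u_0(\eps x).
\]
The lattice becomes $h\Z$, and {\sf A} gives $hT\le T_0N^{-2\kappa}$. We write
w.h.p.\ for ``with probability tending to one''. Let $\tilde N_y$ be the
compensated counting process of the exchanges across $(y,y+h)$. Its intensity
is $c_y=h^{-2}+h^{-1}c(\omega(y),\omega(y+h))$.

The first step replaces the particles by a viscous system with controlled errors.

\begin{proposition}[Chapman--Enskog reduction]\label{P1}
There is an adapted $\Sigma$-valued field $u(t,x)$ such that
\begin{equation}\label{spde}
 \dd u+(f(u)-u_x)_x\,dt=(b\,dt+\dd M)_x,\qquad
 \dd M=\sum_{y\in h\Z}W_y\,\dd\tilde N_y,
\end{equation}
where the $W_y$ are predictable and, for all $t$ and $x$,
\begin{equation}\label{Wb}
 |W_y|+|\partial_xW_y|\le Ch^2e^{-|x-y|},\qquad
 \|b\|_{L^2(x,x+1)}\le Ch\log^2h .
\end{equation}
The sum in \eqref{hdl} differs from $\eps\int\phi(\eps x)u(t/\eps,x)\,dx$ by at
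most $C(\phi)\eps$. Moreover $\|u(0)-\bar u_0\|_{L^2(|x|\le X+1)}\le C\delta$
w.h.p.
\end{proposition}

Modify $f$ away from $\Sigma$ so that all its derivatives are bounded. Take a
cutoff $\zeta$ with bounded gradient, equal to $1$ on $[-X,X]$ and to $0$ for
$|x|\ge X+1$. Let $\tilde u$ solve \eqref{spde} with $\zeta b,\zeta M$ in place
of $b,M$, and with datum $\zeta u(0)+(1-\zeta)\bar u_0$.

The energy injected by $M$ up to time $T$ can be of order $hT^2$, which need not
be small. The second step removes it, by showing that viscosity dissipates it
frequency by frequency. Let $\lambda_i,r_i,l_i$ be the eigenvalues and the dual
right and left eigenvectors of $A$ near $u^*$. A star denotes their values at
$u^*$, and we normalize $l_i^*r_i(u)=1$. Fix an even integer $q>6/\kappa$, and put
$\Gamma:=N^{-\kappa/2}T^{-1/2}$.

\begin{proposition}[Damping estimate]\label{P2}
Let $U$ be continuous, adapted and close to $u^*$, with
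$\|U_x\|_1+\|U_x\|_\infty\le1$ up to a stopping time $T_*\le T$. Equations
\eqref{Yeq} below define adapted fields $Z_i$, with $Z_i(0)=0$, such that
\begin{equation}\label{Zeq}
 \dd Z_i+(\lambda_i(U)Z_{i,x}-Z_{i,xx})\,dt=l_i(U)(\zeta\,\dd M)_x+F_i\,dt .
\end{equation}
W.h.p., for all $t<T_*$ and $g\in H^1$,
\begin{equation}\label{Zbd}
\begin{gathered}
 \|Z(t)\|_q\le\Gamma,\qquad \int_0^{T_*}\!\!\!\int|Z|^4\le N^{-\kappa},\\
 \int|F||g|\le\Gamma\Big(\int|U_x|g^2+g_x^2\Big)^{1/2}.
\end{gathered}
\end{equation}
\end{proposition}

The third step constructs a profile $U$ of small variation that follows the
random displacement of the waves. What remains is controlled in $L^2$.

\begin{proposition}[Goodman estimate]\label{P3}
For $\delta$ small, w.h.p.\ one has on $[0,T]$
\[
 \tilde u=U+\sum_i(Z_i+v_i)\,r_i(U),\qquad \|Z\|_q\le\Gamma,\qquad
 \|v\|_2^2\le\delta .
\]
Here $U(t,-\infty)=u_0(-\infty)$ and $\TV(U)\le C\delta$, and the residual
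$\Res:=U_t+f(U)_x-U_{xx}$ satisfies
\[
 \|U(0)-\bar u_0\|_1+\int_0^T\|\Res\|_1\,dt\le C\sqrt T .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The difference $w=\tilde u-u$ solves a linear equation $w_t+(Bw)_x=w_{xx}+\cdots$
with $B$ bounded. Its datum and forcing are supported in $|x|\ge X$. Use the
$L^2$ estimate with weight $e^{-|x|/2}$, treating $M$ as a process of finite
variation. By \eqref{Wb},
\[
 \E\sup_{t\le T}\|e^{-|x|/2}w\|_2\le Ce^{CT}\,Th^{-1}e^{-X/4}.
\]
Hence $\sup_t\|w\|_{L^2(|x|\le X/4)}\to0$ in probability.

On a time step $[s,s']$ of length at most one, Duhamel's formula gives
$\|U(s')-\cS_{s'-s}U(s)\|_1\le C\int_s^{s'}\|\Res\|_1$. Summing over the steps
with \eqref{BB}, we get $\|U(t)-\cS_t\bar u_0\|_1\le C\sqrt T$. On an interval of
length $CT$, the $L^1$ norms of $w$, $v$ and $Z$ are also at most $C\sqrt T$.
Therefore
\[
 \eps\int|\phi(\eps x)|\,|u-\cS_t\bar u_0|\,dx\le C\sqrt\eps
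 \qquad\text{for all } t\le T,\ \text{w.h.p.}
\]
Since $\cS_t\bar u_0(x)=u^\eps(\eps t,\eps x)$, Proposition \ref{P1} and the
convergence $u^\eps\to u^0$ finish the proof.
\end{proof}

\subsection*{Discussion and open problems}

For one conservation law, hydrodynamics past shocks is known for attractive
processes \cite{Re}. For systems, the relative entropy method
\cite{Yau,OVY,TV} stops when the solution ceases to be smooth. Fritz and T\'oth
\cite{FT} crossed that time for a process of the form \eqref{rates} with $n=2$
and $N\eps^2\to\infty$. They showed that all limit points are entropy solutions.
Their method was carried over to isothermal chains in \cite{Fr,MO}. It allows
large data, but relies on the many entropies of a $2\times2$ system. The
weak--BV uniqueness theorem of \cite{CKV} also concerns $2\times2$ systems.
To our knowledge, Theorem \ref{main} is the first result past shocks for
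general exchange rates and any number of conservation laws, and it identifies
the limit.

The plan comes from the work of Mascia and Zumbrun \cite{MZ} on a single
relaxation shock: reduce to a viscous system while keeping the errors, absorb
these in the dissipation, and close with the weights of Goodman \cite{Go}. Here
the shock is replaced by an arbitrary pattern of weak waves, and the
perturbation contributes to the weights. Several other ingredients are borrowed.
The travelling wave basis and the area functional are from \cite{BB}. Shifting
the waves to create damping is the idea of $a$-contraction \cite{KV}, applied to
BV solutions of the barotropic Euler equations in \cite{CKaV}. Subtracting a
linear stochastic field follows \cite{DD}, and \eqref{coerc} is a variant of an
inequality in \cite{Da}. Composing a process with its limiting flow is a
familiar device in weak error analysis \cite{TT}. The main new tool is the
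system \eqref{aux}, which keeps the total variation bounded under a shift that
is only square integrable.

We do not remove the stirring, and {\sf A} misses the range of \cite{FT} by a
factor $N^\kappa$. Large data and rates depending on more than two sites also
remain open. The two-site form of the rates is used only in Proposition
\ref{P1}. The other two propositions hold for any smooth flux satisfying {\sf B}.

\subsection*{Notation and basic tools}

Constants in $C$ and $\lesssim$ depend on $c$ and $u^*$, and in Section \ref{s3}
on $q$. Constants in $O(\cdot)$ may also depend on the parameters $K,\beta,C_0$
of Section \ref{s4}, which are fixed before $\delta$. A quantity is $o(\delta)$ if
its ratio to $\delta$ is small for $\delta$ small and then $N$ large. The symbol
$\iint$ denotes integration in space and time.

We use $\|g\|_\infty^2\le\|g\|_2\|g_x\|_2$. We also use Gronwall's lemma in this
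form: if $g\ge0$ is bounded, $0\le\vartheta<1$, and
$g(t)\le at^{-\vartheta}+C\int_0^t(t-s)^{-1/2}g(s)\,ds$ on $(0,1]$, then
$g\lesssim at^{-\vartheta}$.

If $g_t+\lambda g_x-g_{xx}=g_1+g_2$ on $(t-1,t]\times(x-2,x+2)$, with $\lambda$
constant, the interior Schauder estimate in the space variable \cite{Br} and
Duhamel's formula give
\begin{equation}\label{sch}
 \|g(t)\|_{C^{5/2}(x-1,x+1)}\lesssim\sup|g|+\sup_s\|g_1(s)\|_{C^{1/2}}
 +\int_{t-1}^t\|g_2(s)\|_{C^{5/2}}\,ds .
\end{equation}
For $t<1$ one starts at time $0$ and adds the $C^{5/2}$ norm of the datum.

Finally, let $\mu_1,\mu_2\ge0$ satisfy
$\partial_t\mu_k+\partial_x(\lambda_k^*\mu_k+\mathcal J_k)=\sigma_k$, with
$\sup_t\|\mu_k\|_1+\iint|\sigma_k|\le V$. Differentiating in time the integral of
$\mu_1$ against the Goodman weight $\int_{-\infty}^x\mu_2$ gives
\begin{equation}\label{good}
 (\lambda_2^*-\lambda_1^*)\iint\mu_1\mu_2\le3V^2
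 +\iint\bigl(|\mathcal J_1|\mu_2+|\mathcal J_2|\mu_1\bigr).
\end{equation}
The same holds for any two distinct families.

\section{Estimates for the particle system}

Let $\nabla^\pm$ be the forward and backward difference quotients on $h\Z$. Put
$\Delta=\nabla^+\nabla^-$ and $J(\rho)=J(\rho,\rho(\cdot+h))$. The flow $\Phi_t$ of
\[
 \rho_t=\mathcal V(\rho):=\Delta\rho-\nabla^-J(\rho)
\]
preserves $\Sigma$-valued functions, since $\mathcal V^a(\rho)\ge0$ wherever
$\rho^a=0$, for $0\le a\le n$. If $\eta^y$ is the configuration after an exchange
at $(y,y+h)$, then
\begin{equation}\label{drift}
 \sum_yc_y(\eta^y-\eta)=\mathcal V(\eta),\qquad
 \eta^y-\eta=h^2p\,\nabla^-\delta_y,
\end{equation}
with $p=\eta(y+h)-\eta(y)$ and $\delta_y=h^{-1}1_{\{y\}}$.

In the next lemma, $|\cdot|_r$ is the $L^r$ norm on $h\Z$, each site having mass
$h$, with weight $e^{|x-y|}$. Write $\bar t=t+h^2$ and $L=|\log h|$. For $t\le1$,
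the random walk kernel $G_t=e^{t\Delta}$ obeys the standard bounds
\[
 \bigl|\,|x-y|^a\,\nabla^kG_t\delta_y\bigr|_r\lesssim
 \bar t^{\,(a-k-1+1/r)/2},\qquad a\le1,\ k\le3 .
\]

\begin{lemma}\label{Lmicro}
For every $\eta$ and $y$ there are $W,R$ such that
\[
 \Phi_1(\eta^y)-\Phi_1(\eta)=\nabla^-W=\Phi_1'(\eta)(\eta^y-\eta)+\nabla^-R,
\]
with $|W|_\infty+|\nabla^-W|_\infty\lesssim h^2$ and $|R|_2\lesssim h^4L^2$.
\end{lemma}

\begin{proof}
Let $\rho=\Phi_t(\eta)$ and $w=\Phi_t(\eta^y)-\rho$. Then $w=\nabla^-W$, where
\[
 W_t=\Delta W-\bigl(J(\rho+w)-J(\rho)\bigr),\qquad W(0)=h^2p\,\delta_y .
\]
The bracket is bounded by $C(|w|+|w(\cdot+h)|)$. With $g_t=\nabla^-G_t\delta_y$,
Duhamel's formula and Gronwall's lemma give
\begin{equation}\label{wbd}
 |w|_2\lesssim h^2\bar t^{\,-3/4},\qquad |w-h^2p\,g_t|_2\lesssim h^2\bar t^{\,-1/4}.
\end{equation}
Inserting the first bound in Duhamel's formula yields
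$|W(1)|_\infty+|w(1)|_\infty\lesssim h^2$.

Let $R$ be $W$ minus the solution of the linearized problem, and let $J_2$ be the
bilinear part of $J$. Then $R(0)=0$ and
\[
 R_t=\Delta R-J'(\rho)\nabla^-R-J_2(w,w(\cdot+h)).
\]
Put $\gamma_t=g_t\,g_t(\cdot+h)$. By \eqref{wbd}, the term $J_2(w,w(\cdot+h))$
equals $h^4J_2(p,p)\gamma_t$ up to an error with
$|\cdot|_1\lesssim h^4\bar t^{\,-1}$. We claim that
$R^0(t):=\int_0^tG_{t-s}\gamma_s\,ds$ satisfies
\begin{equation}\label{R0}
 |\nabla^-R^0(t)|_1\lesssim L\,\bar t^{\,-1},\qquad |R^0(1)|_2\lesssim L .
\end{equation}

The claim rests on a cancellation. With $\Omega(\xi)=4h^{-2}\sin^2(h\xi/2)$, the
mass of $\gamma_s$ is
\[
 \nu(s)=\frac1{2\pi}\int_{-\pi/h}^{\pi/h}\Omega\,e^{-2s\Omega}\cos(h\xi)\,d\xi,
 \qquad\text{so that}\quad\int_0^\infty\nu(s)\,ds=0 .
\]
As $|\nu(s)|\lesssim\bar s^{\,-3/2}$, the primitive $\bar\nu(s)=\int_0^s\nu$
satisfies $|\bar\nu(s)|\lesssim\bar s^{\,-1/2}$. Write
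$\gamma_s=\nu(s)\delta_y+\nabla^-k_s$, where
$|k_s|_1\lesssim\bigl||x-y|\gamma_s\bigr|_1\lesssim\bar s^{\,-1}$. Integrating by
parts in $s$,
\[
 R^0(t)=\bar\nu(\tfrac t2)G_{t/2}\delta_y
 +\int_0^{t/2}\!\bigl(\bar\nu\,\Delta G_{t-s}\delta_y+\nabla^-G_{t-s}k_s\bigr)ds
 +\int_{t/2}^tG_{t-s}\gamma_s\,ds .
\]
The kernel bounds and $|\gamma_s|_1\lesssim\bar s^{\,-3/2}$ now give \eqref{R0}.

The function $R'=R+h^4J_2(p,p)R^0$ solves
$R'_t=\Delta R'-J'(\rho)\nabla^-R'+F'$, with
$|F'|_1\lesssim h^4L\bar t^{\,-1}$. Gronwall's lemma gives
$|\nabla^-R'|_1\lesssim h^4L^2t^{-1/2}$. Hence
\[
 |R'(1)|_2\lesssim\int_0^1(1-s)^{-1/4}\bigl(|\nabla^-R'|_1+|F'|_1\bigr)ds
 \lesssim h^4L^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Set $\rho=\Phi_1(\eta(t))$. The influence of a site on $\rho(x)$ decays
exponentially with the distance, so $\rho(x)$ evolves by the absolutely
convergent sum of its jumps. By \eqref{drift}, Lemma \ref{Lmicro} and the flow
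identity $\Phi_1'\mathcal V=\mathcal V\circ\Phi_1$,
\[
 \dd\rho=\Big(\mathcal V(\rho)+\nabla^-\sum_yc_yR_y\Big)dt
 +\nabla^-\sum_yW_y\,\dd\tilde N_y .
\]
There are $h^{-1}$ bonds per unit length. Thus $\sum c_yR_y$ has $L^2$ norm
$\lesssim hL^2$ on each unit interval.

Duhamel's formula and Gronwall's lemma give
$\|\nabla^+\Phi_t\eta\|_\infty\lesssim t^{-1/2}$. Restarting at $t=1/2$ gives
$\|\Delta\rho\|_\infty\lesssim1$. Let $I$ be piecewise linear interpolation and
$\tilde Ig(x)=h^{-1}\int_{x-h}^xIg$, so that $I\nabla^-=\partial_x\tilde I$. For
$u:=I\rho$,
\[
 \bigl|\tilde I(\nabla^+\rho-J(\rho))-u_x+f(u)\bigr|\lesssim h .
\]
This proves \eqref{spde} and \eqref{Wb}, after renaming $\tilde IW_y$ as $W_y$.
The statement on $\phi$ follows by summation by parts, because
$\rho-\eta=\nabla^-\int_0^1(\nabla^+\Phi_s\eta-J(\Phi_s\eta))\,ds$ and the
integral is bounded.

Let $\rho^0$ be the restriction of $\bar u_0$ to $h\Z$. Independence gives
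$\E|G_t(\eta(0)-\rho^0)|^2\lesssim ht^{-1/2}$. Gronwall's lemma in the norm
$\sup_x(\E|\cdot|^2)^{1/2}$ yields $\E|\Phi_1\eta(0)-\Phi_1\rho^0|^2\lesssim h$,
and $hX\to0$. Likewise $\TV(\Phi_t\rho^0)\lesssim\delta$ for $t\le1$, so that
$\|I\Phi_1\rho^0-\bar u_0\|_2\lesssim\delta$ by Duhamel's formula. The last
assertion follows.
\end{proof}

\section{Estimates for the fluctuations}\label{s3}

Let $\Pi_j$ be the Fourier multiplier $\hat\pi(2^j\xi)$, where $\hat\pi$ is smooth
and even, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define $j_*$ by
$4^{j_*}\le T<4^{j_*+1}$. Set
\[
 P_0=1-\Pi_1,\qquad P_j=\Pi_j-\Pi_{j+1}\quad(0<j<j_*),\qquad P_{j_*}=\Pi_{j_*}.
\]
For $j<j_*$ put $Q_j=1-\Pi_{j+2}$ and $B_j=c_04^{-j}\Pi_{j+3}$, and let
$Q_{j_*}=1$, $B_{j_*}=0$. Then $\sum P_j=1$, $Q_jP_j=P_j$ and $Q_jB_j=0$. Write
$\varrho_j(x)=2^{-j}(1+2^{-j}|x|)^{-4}$ and
$d_j=C_1|U_x|+\varrho_j*|U_x|$, where $C_1$ bounds the $|\nabla\lambda_i|$.

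For each $i$ and $j$, let $Y=Y_{ij}$ solve
\begin{equation}\label{Yeq}
 \dd Y+\bigl(\lambda_i(U)Y_x-Y_{xx}+B_jY+d_jY\bigr)dt
 =P_j\bigl(l_i(U)(\zeta\,\dd M)_x\bigr)
\end{equation}
with $Y(0)=0$, and put $Z_i=\sum_jQ_jY_{ij}$. The right side has finite variation
in $L^2\cap L^\infty$, so \eqref{Yeq} is solved path by path.

\begin{lemma}
If $c_0$ is small, then for $r\in\{4,q\}$ and $j<j_*$,
\begin{equation}\label{coerc}
 \int Y^{r-1}(-Y_{xx}+B_jY)\ge\tfrac12c_04^{-j}\|Y\|_r^r .
\end{equation}
\end{lemma}

\begin{proof}
With $\mathcal Y=|Y|^{r/2-1}Y$, the first term is a positive multiple of
$\|\mathcal Y_x\|_2^2$. Since
$|Y(x)-Y(x')|^{r/2}\lesssim|\mathcal Y(x)-\mathcal Y(x')|$, we have
$\|Y(\cdot+s)-Y\|_r^r\lesssim s^2\|\mathcal Y_x\|_2^2$. Hence
$\|\Pi_{j+3}Y-Y\|_r^r\lesssim4^j\|\mathcal Y_x\|_2^2$. By Young's inequality,
\[
 \int Y^{r-1}B_jY\ge\tfrac12c_04^{-j}\|Y\|_r^r-Cc_0\|\mathcal Y_x\|_2^2 .\qedhere
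\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
An exchange at $y$ changes $Y$ by $\Delta_y=P_j(l_i(U)(\zeta W_y)_x)$. For $j\ge1$,
move the derivative onto the kernel of $P_j$ and onto $l_i(U)$. With
$n_j=4^{-j}1_{|x|\le X+1}+|U_x|^2$, we obtain from \eqref{Wb}, for every $j$,
\[
 |\Delta_y(x)|\lesssim h^2\int\varrho_j(x-x')\,n_j(x')^{1/2}e^{-|x'-y|}\,dx' .
\]
So $|\Delta_y|\lesssim h^22^{-j}$, and
$\sum_yc_y\Delta_y^2\lesssim h2^{-j}\varrho_j*n_j$ by Cauchy--Schwarz. The
second-order terms in It\^o's formula for $\|Y\|_r^r$ are thus bounded by
\[
 C\int\bigl(h2^{-j}Y^{r-2}+(h2^{-j})^{r/2}\bigr)\,\varrho_j*n_j .
\]
Here $\varrho_j*n_j\lesssim4^{-j}+\varrho_j*|U_x|$ and $\int n_j\lesssim4^{-j}X$.
The transport term is absorbed by $C_1|U_x|$. Using Young's inequality and
\eqref{coerc}, the process $H=e^{-t/T}\|Y\|_r^r$ satisfies
\[
 \dd H+C^{-1}4^{-j}H\,dt\le C4^{-j}X(h2^{-j})^{r/2}dt
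 +\dd(\text{local martingale}).
\]
For $j=j_*$, the factor $e^{-t/T}$ takes the place of \eqref{coerc}.

With $r=4$ we get $\E\iint Y_{ij}^4\lesssim TXh^24^{-j}$. Summing the $L^4$ norms,
$\E\iint|Z|^4\lesssim(hT)^2\log^2N$, which gives the second bound in \eqref{Zbd}.
With $r=q$, the maximal inequality for supermartingales gives, w.h.p.,
$\sup_t\|Y_{ij}\|_q\le N^{3/q}(h2^{-j})^{1/2}$ for all $i,j$. Since $q>6/\kappa$,
\begin{equation}\label{Ysum}
 \sup_t\sum_{i,j}2^{j/2}\|Y_{ij}\|_q\lesssim N^{3/q}h^{1/2}\log N\ll\Gamma .
\end{equation}
This proves the first bound.

Applying $Q_j$ to \eqref{Yeq} and summing gives \eqref{Zeq}, with
\[
 F_i=\sum_jF_{ij},\qquad F_{ij}=[\,1-Q_j,\lambda_i(U)\,]Y_x-Q_j(d_jY).
\]
Integrate by parts in the commutator, and use the rapid decay of the kernel of
$\Pi_{j+2}$. This gives
\[
 |F_{ij}|\lesssim d_j|Y|+\varrho_j*(d_j|Y|)+d_j\,\varrho_j*|Y| .
\]
By H\"older's inequality, $\int d_j(Y^2+(\varrho_j*|Y|)^2)\lesssim\|Y\|_q^2$. From
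$g(x)^2\le2g(x')^2+2|x-x'|\,\|g_x\|_2^2$ we get
\[
 \int d_j\bigl(g^2+(\varrho_j*|g|)^2\bigr)\lesssim\int|U_x|g^2+2^j\|g_x\|_2^2 .
\]
Cauchy--Schwarz and \eqref{Ysum} give the third bound.
\end{proof}

\section{The reduced system for the wave densities}\label{s4}

Following \cite[Section 4]{BB}, consider the travelling wave equations $U'=V$,
$V'=(A(U)-\sigma)V$, $\sigma'=0$ near $(u^*,0,\lambda_i^*)$. A $C^{12}$ center
manifold is a graph over $(U,l_i^*V,\sigma)$, and it contains the equilibria $V=0$.
For $\alpha=(i,\pm)$ we may therefore write it as $V=mR_\alpha(U,m,\sigma)$, with
$m=\pm l_i^*V$. Put $\lambda_\alpha=\pm l_i^*AR_\alpha$. Invariance reads
\begin{equation}\label{tw}
 (A-\lambda_\alpha)R=m\bigl(R_uR+(\lambda_\alpha-\sigma)R_m\bigr).
\end{equation}
At $m=0$ this gives $R_\alpha=\pm r_i(U)$ and $\lambda_\alpha=\lambda_i(U)$. In
particular, all $\sigma$-derivatives of $R_\alpha$ and $\lambda_\alpha$ are $O(m)$.

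We look for $U$ with $U_x$ close to $\sum m_\alpha R_\alpha$, where the $2n$
densities $m_\alpha$ are positive. They will be pushed by the remainder $v$. A
source linear in $v$ need not be integrable in time. For this reason we evaluate
$R_\alpha$ at a second density $\theta_\alpha$, which is carried along with
$m_\alpha$ but is not compressed by the push.

Let $K$ be large, $\beta$ small, and $\Lambda=\delta^{-1/2}$. Let $\chi$ be a smooth
even probability density, supported in $[-1,1]$ and positive on
$[-\frac12,\frac12]$. Let $\varphi$ be the probability density proportional to
$(1+\beta^2x^2)^{-2}$. Then $|\varphi'|\le2\beta\varphi$,
$|\varphi^{(k)}|\lesssim\beta^k\varphi$ and $\varphi*\varphi\lesssim\varphi$.
Define $\Theta\in L^1\cap L^\infty$ by $(\Theta*g)_x=\varphi*g-g$.

We usually drop the index $\alpha=(i,\pm)$, and write $m'$ for the density of
$(i,\mp)$. From now on $R_\alpha$ and $\lambda_\alpha$ are evaluated at
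$(U,\theta,\chi*\tau)$, and
\begin{gather*}
 \tau=\lambda_\alpha-\theta_x/m,\qquad \psi=m_x/m,\qquad
 d=\theta-m,\qquad e=d/m,\\
 v_i=l_i(U)(\tilde u-U)-Z_i,\qquad \pi=\mp K\chi*v_i,\qquad
 a=\lambda_\alpha+\pi,\\
 s=a-\psi,\qquad D=\partial_t+s\,\partial_x,\qquad
 z=U_x-\textstyle\sum_\alpha m_\alpha R_\alpha .
\end{gather*}
The implicit equation for $\tau$ is a contraction, since $\theta$ will be small.
The system is \eqref{Yeq} together with
\begin{equation}\label{aux}
\left\{\begin{aligned}
 &m_t+(sm)_x=S-\Lambda mm',\\
 &D\theta+\theta\tau_x=S-\Lambda\theta m'-\varpi d,\\
 &U_t+\textstyle\sum_\alpha s_\alpha m_\alpha R_\alpha=z_x+\Theta*z,
\end{aligned}\right.
\end{equation}
where
\begin{gather*}
 S_{(i,\pm)}=\varphi*\Big[(l_i^*z)_\pm
 +\delta^{1/4}\!\!\sum_{\alpha=(i,+),(i,-)}\!\!m_\alpha(|\psi_\alpha|-3\beta)_+\Big],\\
 \varpi=\beta^{-1/2}\chi*(|e|-\beta)_+ .
\end{gather*}
The first part of $S$ turns the defect $z$ into new waves. The second part, and
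$\varpi$, keep $\psi$ and $e$ small. The data are
\[
 U=\varphi*\bar u_0,\qquad
 m=\theta=w:=\varphi*|\partial_x\bar u_0|+\delta\varphi .
\]
Since $s-\tau=\pi+d_x/m$, system \eqref{aux} is equivalent to
\begin{equation}\label{heat}
\left\{\begin{aligned}
 &m_t+(am)_x-m_{xx}=S-\Lambda mm',\\
 &d_t+ad_x-d_{xx}=m\pi_x-(\tau_x+\Lambda m'+\varpi)d,\\
 &U_t-U_{xx}=-\textstyle\sum_\alpha m(aR+R_x)+\Theta*z .
\end{aligned}\right.
\end{equation}

Put $\bar m_i=m_{(i,+)}+m_{(i,-)}$ and $\bar m=\sum\bar m_i$. Let $T_*\le T$ be the
largest time before which the solution exists and satisfies
\begin{gather}
 \|\psi\|_{C^{5/2}}+\|e\|_{C^{5/2}}\le\beta^{7/8},\qquad
 \|U-u^*\|_{C^{5/2}}\le\delta^{1/2},\label{H1}\\
 \sup_t\bigl(\|\bar m\|_1+\|z\|_1\bigr)
 +\iint\Big(|z|+|z_x|+\sum S_\alpha\Big)\le C_0\delta,\label{H2}\\
 \mathcal E:=\sup_t\|v\|_2^2+\iint\bigl(|v_x|^2+\bar m|v|^2\bigr)\le\delta .
 \label{H3}
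\end{gather}
W.h.p.\ these hold strictly at $t=0$, where $\|v\|_2=O(\delta)$ by Proposition
\ref{P1}.

Local existence and uniqueness follow by contraction from \eqref{sch}, path by
path, in the class
\[
 \log(m/w)\in C^{7/2},\quad e\in C^{5/2},\quad U_x/w\in C^{3/2},\quad Y\in L^2 .
\]
Indeed, $S/m$ is bounded in this class because $\varphi*w\lesssim w$. The field
$v$ enters only through $\chi*v$. The only term of top order on the right of
\eqref{heat} is $\tau_xd$, and it carries the small factor $e$. By uniqueness,
the solution is adapted and $T_*$ is a stopping time.

The jumps of $l_i(U)\tilde u$ and $Z_i$ cancel, so $v$ is continuous in $L^2$. The
data of \eqref{heat} are smooth, so $(m,d,U)$ has more regularity than
\eqref{H1} requires, and the norms in \eqref{H1} are continuous in time. While
\eqref{H1}--\eqref{H3} hold, Gronwall's lemma in \eqref{heat} bounds $m/w$, $w/m$
and $|U_x|/w$ on bounded time intervals. Thus the solution continues unless one
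of these inequalities becomes an equality. All integrals absorbed below are
finite.

On $[0,T_*)$, each $m$ varies by a bounded factor on unit intervals, and
$\|m\|_\infty\le\|m_x\|_1=O(\delta)$. The functions $a-\lambda_i^*$, $\pi$ and
$\Lambda m'$ are $O(\delta^{1/2})$ in $C^{5/2}$, and
$\|\tau-\lambda_i^*\|_{C^{3/2}}\lesssim\beta^{7/8}$.

\begin{lemma}\label{Lpt}
For $\beta$ small and then $\delta$ small, on $[0,T_*)$,
\[
 \|\psi\|_{C^{5/2}}+\|e\|_{C^{5/2}}\lesssim\beta,\qquad
 \|U-u^*\|_{C^{5/2}}=O(\delta^{3/4}).
\]
\end{lemma}

\begin{proof}
From \eqref{aux} and \eqref{heat},
\begin{align}
 \psi_t&=\psi_{xx}+(2\psi-a)\psi_x+(S_x-\psi S)/m+O(\delta^{1/2}),\notag\\
 De&=(1+e)(\pi+e_x+e\psi)_x-(S/m+\varpi)e .\label{eeq}
\end{align}
Where $|\psi|=4\beta$, we have $|\psi|\ge\frac72\beta$ on an interval of length
$\beta$. So $S/m\ge c_\beta\delta^{1/4}$ there, for some $c_\beta>0$. As
$|S_x|\le2\beta S$, the term $(S_x-\psi S)/m$ has the sign of $-\psi$ and dominates
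$O(\delta^{1/2})$. Where $|e|=2\beta$, we have $|e|\ge\frac32\beta$ on an interval
of length $\beta^{1/8}$. So $\varpi\gtrsim\beta^{5/8}$ there, and $\varpi e$
dominates $e\psi_x$ and $\pi_x$. The maximum principle gives $|\psi|\le4\beta$
and $|e|\le2\beta$. Hence $\|\varpi\|_{C^1}\lesssim\beta^{1/2}$.

Since $|m_t-S|\lesssim m$, we have
\[
 m(t',x')+\int_{t'}^tS(\cdot,x')\lesssim m(t,x)\qquad
 \text{for } |x-x'|\le2,\quad 0\le t-t'\le1 .
\]
Apply \eqref{sch} to $m_x$, with $\lambda=\lambda_i^*$ and $g_2=S_x$. The other
terms are $O(\delta^{1/2})m$ in $C^{1/2}$, so $\|\psi\|_{C^{5/2}}\lesssim\beta$.
Apply it next to $d$, whose forcing is $\lesssim\beta^{11/8}m$ in $C^{1/2}$. This
gives $\|e\|_{C^{5/2}}\lesssim\beta$.

Finally, $U-u^*=O(\delta)$ by \eqref{H2}. The function $\Theta*z$ is $O(\delta)$
and its derivative is $O(\delta^{1/2})$. So the right side of the equation for $U$
is $O(\delta^{3/4})$ in $C^{1/2}$, and \eqref{sch} applies once more.
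\end{proof}

Let $\bar\chi=1_{[-1,1]}$, and define the bounded function
\[
 \cW:=|z|+|z_x|+|\Theta*z|+\sum_{\alpha\ne\gamma}m_\alpha m_\gamma
 +\sum_\alpha m^2\,\bar\chi*|\tau_x| .
\]

\begin{lemma}\label{Lint}
The left side of \eqref{H2} is at most $C\delta+o(\delta)$, with $C$ independent of
$C_0$. Moreover $\iint\cW=O(\delta)$, $\iint md^2=O(\delta^3)$, and
\begin{equation}\label{res}
 \Big|\Res+\sum_\alpha m\pi R\Big|\lesssim\cW+\sum_\alpha m|d| .
\end{equation}
\end{lemma}

\begin{proof}
{\sf 1.} {\it Interactions.} Integrating the equation for $m$ gives
$\Lambda\iint mm'=O(\delta)$. For two different families apply \eqref{good}, with
$V=O(\delta)$ and $|\mathcal J|\lesssim\beta^{7/8}m$. Altogether,
\begin{equation}\label{inter}
 \sum_{\alpha\ne\gamma}\iint m_\alpha m_\gamma=O(\delta^{3/2}).
\end{equation}

{\sf 2.} {\it The two densities.} The function $H(e)=e-\log(1+e)$ satisfies
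$0\le H\le e^2/(1+e)$. By \eqref{eeq},
\[
 \frac{d}{dt}\int mH(e)\le-\int d_x\Big(\pi+\frac{d_x}m\Big)
 -\int\frac{m\varpi e^2}{1+e}.
\]
Since $e(0)=0$, and $\iint m\pi^2=O(\delta)$ by \eqref{H3},
\begin{equation}\label{dbd}
 \iint\bigl(d_x^2/m+m\varpi e^2\bigr)=O(\delta).
\end{equation}
As $\|d\|_\infty^2\le\|m\|_1\int d_x^2/m$, this gives $\iint md^2=O(\delta^3)$.
Within distance $\beta/2$ of a point where $|e|>\beta$, we have $|e|\ge\beta/2$.
Fubini's theorem then gives $\int m(|e|-\beta)_+=O(1)\int m\varpi e^2$. Therefore
\begin{equation}\label{pen}
 \iint m(\varpi+|\varpi_x|)=O(\delta).
\end{equation}

{\sf 3.} {\it The equation for $\tau$.} Differentiating the definition of $\tau$
and using \eqref{aux}, we find
\begin{gather}
 mD\tau=(\theta\tau_x)_x+g,\label{taueq}\\
 g=mD\lambda_\alpha-(S-\Lambda\theta m'-\varpi d)_x+(S-\Lambda mm')\,\theta_x/m .
 \notag
\end{gather}
The terms containing $s_x$, and with them $\pi_x$, have cancelled. Put
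$G=|DU|+|D\theta|+m|D(\chi*\tau)|$, so that $|DR|+|D\lambda_\alpha|\lesssim G$. By
\eqref{H2} and \eqref{pen},
\begin{equation}\label{gbd}
 \iint|g|\lesssim\iint mG+O(\delta).
\end{equation}
The three parts of $G$ satisfy
\begin{align*}
 |DU|&\lesssim\textstyle\sum_{\gamma\ne\alpha}m_\gamma+|z|+|z_x|+|\Theta*z|,\\
 |D\theta|&\lesssim m|\tau_x|+S+\Lambda mm'+m\varpi,\\
 |D(\chi*\tau)|&\lesssim\bar\chi*\bigl(|\tau_x|+|g|/m\bigr).
\end{align*}
In the first line the contribution of $m_\alpha$ cancels. For the third, insert
\eqref{taueq} in $\chi*\tau_t$ and integrate by parts. Hence
\begin{equation}\label{Gbd}
 \iint mG\lesssim\iint m^2|\tau_x|+O(\delta)\iint|g|+O(\delta^{3/2}).
\end{equation}

{\sf 4.} {\it The area functional.} Let $B(\xi)=(\xi^2+\iota^2)^{1/2}$, with
$0<\iota<1$. Differentiate in time the integral of
$B(\tau(x)-\tau(x'))\,m(x)m(x')$ over $\R^2$. By \eqref{taueq},
\[
 \iint\theta\tau_x^2\Big(\int B''(\tau(x)-\tau(x'))\,m(x')\,dx'\Big)
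 =O(\delta)\Big(\delta+\iint|g|\Big).
\]
Where $\tau_x\ne0$, the lower limit of the inner integral as $\iota\to0$ is at least
$2m(x)/|\tau_x(x)|$. By Fatou's lemma,
$\iint m^2|\tau_x|=O(\delta)(\delta+\iint|g|)$. Together with \eqref{gbd} and
\eqref{Gbd}, this gives
\[
 \iint|g|=O(\delta),\qquad\iint m^2|\tau_x|=O(\delta^2),\qquad
 \iint mG=O(\delta^{3/2}).
\]
In particular $\iint\cW=O(\delta)$.

{\sf 5.} {\it The penalty in $S$.} Let $\xi=\tau-\lambda_i^*$. Differentiating
$\int m\xi^2$ gives $\iint m\tau_x^2=O(\delta)$. Now multiply
$-\theta_x=m(\xi+O(\delta^{1/2}))$ by $\mathrm{sgn}(\xi)(|\xi|-\beta)_+^2$ and
integrate by parts:
\[
 \frac\beta2\int m(|\xi|-\beta)_+^2\le2\int\theta(|\xi|-\beta)_+|\tau_x| .
\]
Thus $\iint m(|\xi|-\beta)_+^2=O(\delta)$. We have
$\psi=-\xi-d_x/m+O(\delta^{1/2})$. So where $|\psi|>3\beta$, either $|\xi|\ge2\beta$
or $|d_x/m|\ge\beta/2$. With \eqref{dbd},
\[
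 \delta^{1/4}\iint m(|\psi|-3\beta)_+=O(\delta^{5/4}).
\]

{\sf 6.} {\it The defect.} From \eqref{aux},
\[
 z_t-z_{xx}+z=\varphi*z-\sum_\alpha(S-\Lambda mm')R-\sum_\alpha m\,DR .
\]
We have $R_{(i,\pm)}=\pm r_i^*+O(\delta^{1/2})$ and
$\sum_i(S_{(i,+)}-S_{(i,-)})r_i^*=\varphi*z$. The right side therefore has
space-time $L^1$ norm $O(\delta^{3/2})$. As $\|z(0)\|_1\lesssim\delta$, Duhamel's
formula gives
\[
 \sup_t\|z\|_1+\iint(|z|+|z_x|)\le C\delta+o(\delta).
\]
By Step 5, the same bound holds for $\iint S$, and then for $\sup_t\|\bar m\|_1$.

{\sf 7.} {\it The residual.} By \eqref{heat},
\[
 \Res=\sum_\alpha m\bigl((A-a)R-R_x\bigr)+Az+\Theta*z .
\]
Write $\tilde\tau=\chi*\tau$. Identity \eqref{tw} at $(U,\theta,\tilde\tau)$ and
the relation $\theta_x=m(\lambda_\alpha-\tau)$ give
\begin{align*}
 (A-\lambda_\alpha)R-R_x={}&d\bigl(R_uR+(\lambda_\alpha-\tilde\tau)R_m\bigr)
 +m(\tau-\tilde\tau)R_m\\
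 &-R_u(U_x-mR)-R_\sigma\tilde\tau_x .
\end{align*}
Since $R_\sigma=O(m)$, this proves \eqref{res}.
\end{proof}

\section{The estimate for the remainder}

Proposition \ref{P2} applies to the function $U$ just constructed. We work on the
event where \eqref{Zbd} holds and $\|v(0)\|_2=O(\delta)$.

\begin{lemma}\label{Len}
If $K$ is large, depending only on $c$ and $u^*$, then $\mathcal E=o(\delta)$.
\end{lemma}

\begin{proof}
Put $\mu=\bar m+\cW$. Then $|U_t|+|U_x|+|U_{xx}|\lesssim\mu$ and
$\|\mu\|_\infty=O(\delta^{1/2})$. By \eqref{H3},
\begin{equation}\label{L6}
 \iint|v|^6\lesssim\delta^3,\qquad\iint\bar m|v|^4=O(\delta^3).
\end{equation}
As $\cW$ is bounded and $\iint\cW=O(\delta)$, H\"older's inequality gives
\begin{equation}\label{Wv}
 \iint\cW\,(|v|+|v|^2)=O(\delta^{4/3}).
\end{equation}
In particular $\iint\mu|v|^2=O(\delta)$.

{\sf 1.} {\it The equation for $v$.} For $p=\sum v_jr_j(U)$, set
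\[
 H_i(U,v)=l_i(U)\bigl(f(U+p)-f(U)-A(U)p\bigr).
\]
The derivatives of $f$ are bounded. Hence $|H_i|\lesssim\min(|v|,|v|^2)$ and
$|\partial_vH_i|+|\partial_UH_i|\lesssim|v|$ for all $v$.

Subtract the equation for $U$ from that for $\tilde u$, multiply by $l_i(U)$, and
subtract \eqref{Zeq}. The martingale terms cancel. Using \eqref{res} and
$l_i(U)R_{(j,\pm)}=\pm\delta_{ij}+O(m)$, we obtain
\begin{equation}\label{veq}
 v_{i,t}+\lambda_iv_{i,x}-v_{i,xx}+H_i(U,v)_x+K\bar m_iv_i
 =\mathcal F^0_i+\mathcal F_i+\partial_x\mathcal G_i ,
\end{equation}
where $|\mathcal F^0|\lesssim\mu|v|$ and
\begin{align*}
 |\mathcal G|&\lesssim|\zeta b|+(\mu+|Z|)(|v|+|Z|),\\
 |\mathcal F|&\lesssim\mu(|Z|+|\zeta b|)+|F|+\cW+\textstyle\sum m|d|
 +K\bar m\bigl(|\chi*v-v|+\bar m|\chi*v|\bigr).
\end{align*}
We claim that
\begin{equation}\label{small}
 \iint|\mathcal G|^2+\iint|\mathcal F||v|=o(\delta).
\end{equation}
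By \eqref{Wb}, $\iint|\zeta b|^2\lesssim TXh^2\log^4h\to0$. By \eqref{Zbd}, the
integrals $\iint|Z|^4$ and $\iint\cW|Z|^2$ tend to zero. So do
\[
 \iint\bar m|Z|^2\lesssim\Gamma^2T,\qquad
 \iint|Z|^2|v|^2\lesssim\Gamma^2\int\|v\|_{H^1}^2\,dt,\qquad
 \iint|F||v|\lesssim\Gamma\sqrt T .
\]
The terms with $\cW$ and $d$ are covered by \eqref{Wv} and Lemma \ref{Lint}. The
remaining terms gain a positive power of $\|\mu\|_\infty$, because
$\|\chi*v-v\|_2\le\|v_x\|_2$. This proves \eqref{small}.

{\sf 2.} {\it The local energy identity.} Split
$H_i=\sum_jH_{ij}(U,v_j)+H_i^\times$, where $H_{ij}$ is the restriction of $H_i$ to
the $j$th axis. Then $|H_i^\times|\lesssim\Xi:=\sum_{j\ne k}|v_jv_k|$. Multiply
\eqref{veq} by $2v_i$. The term with $H_{ii}$ is a derivative, up to $C\mu v_i^2$.
For $j\ne i$, the term with $H_{ij}$ is bounded by $C(\Xi|v_x|+\mu|v|^2)$. In the
terms with $H_i^\times$ and $\mathcal G_i$ we move the derivative onto $v_i$. The
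result is
\begin{equation}\label{loc}
 (v_i^2)_t+(\lambda_iv_i^2+\mathcal J_i')_x+2v_{i,x}^2+2K\bar m_iv_i^2=\sigma_i',
\end{equation}
with
\begin{align*}
 |\mathcal J_i'|&\lesssim|v_i|\bigl(|v_x|+|v|^2+|\mathcal G|\bigr),\\
 |\sigma_i'|&\lesssim\mu|v|^2+(\Xi+|\mathcal G|)|v_x|+|\mathcal F||v| .
\end{align*}

{\sf 3.} {\it Transversal terms.} Let $\mu_i=\bar m_i+v_i^2$ and
$\mathcal Q=\sum_{i\ne j}\iint\mu_i\mu_j$, so that $\iint\Xi^2\lesssim\mathcal Q$.
By \eqref{aux} and \eqref{loc}, inequality \eqref{good} applies with
\[
 V=O\bigl(\delta+\sqrt{\delta\mathcal Q}\bigr),\qquad
 |\mathcal J_i|\lesssim\beta^{7/8}\mu_i+|\mathcal J_i'| .
\]
For $j\ne i$, Cauchy--Schwarz, \eqref{H3}, \eqref{L6} and \eqref{small} give
\[
 \iint\bar m_j|\mathcal J_i'|=O(\delta^{3/2}),\qquad
 \iint v_j^2|\mathcal J_i'|=O(\delta^{3/2})\bigl(\delta^{1/2}+\mathcal Q^{1/2}\bigr).
\]
Hence $\mathcal Q\le(C\beta^{7/8}+O(\delta))\mathcal Q+O(\delta^{3/2})$, and so
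$\mathcal Q=O(\delta^{3/2})$.

{\sf 4.} {\it Conclusion.} Integrate \eqref{loc} and sum over $i$. We have
\[
 \iint\mu|v|^2\le\sum_i\iint\bar m_iv_i^2+\mathcal Q+o(\delta).
\]
The first term on the right is absorbed if $K$ is large. Therefore
$\mathcal E\lesssim\|v(0)\|_2^2+\mathcal Q+o(\delta)=o(\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Fix $K$ as in Lemma \ref{Len}, and let $C_0$ be three times the constant in Lemma
\ref{Lint}. Then take $\beta$ small, $\delta$ small and $N$ large, in this order.
Only the last choice depends on $\kappa$ and $T_0$.

Lemmas \ref{Lpt}, \ref{Lint} and \ref{Len} improve \eqref{H1}--\eqref{H3} strictly.
So $T_*=T$ w.h.p. The bounds on $\TV(U)$, $v$ and $Z$ are contained in \eqref{H2},
\eqref{H3} and \eqref{Zbd}. Also
$\|U(0)-\bar u_0\|_1\le\|\Theta\|_1\,\delta$. Finally, \eqref{res} gives
\[
 \iint|\Res|\lesssim\iint\cW+\sum_\alpha(C_0\delta T)^{1/2}
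 \Big(\iint m(\pi^2+d^2)\Big)^{1/2}=O(\delta)\sqrt T .\qedhere
\]
\end{proof}

\appendix
\section{The hyperbolicity hypothesis}\label{app}

We justify Remark \ref{rmk}. The rates below include the model of \cite{FT},
where $n=2$.

\begin{lemma}
Suppose that $c(a,b)-c(b,a)=\gamma_a-\gamma_b$, with $\gamma_0,\dots,\gamma_n$
distinct. Then {\sf B} holds at every interior point $u^*$ of $\Sigma$. At such a
point it also holds for all rates sufficiently close to $c$.
\end{lemma}

\begin{proof}
Here $f^a=u^a(\gamma_a-\bar\gamma)$, with $\bar\gamma=\sum_{b=0}^n\gamma_bu^b$. The
function $x\mapsto\sum_{a=0}^nu^a/(\gamma_a-x)$ has a zero between any two
consecutive values $\gamma_a$, hence $n$ distinct real zeros. For such an $x$, the
vector $\xi^a=u^a/(\gamma_a-x)$ satisfies $\sum\xi^a=0$ and $\sum\gamma_a\xi^a=1$.
Therefore
\[
 (f'\xi)^a=(\gamma_a-\bar\gamma)\xi^a-u^a=(x-\bar\gamma)\xi^a .
\]
Simple real eigenvalues persist under small perturbations.
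\end{proof}

\end{document}
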